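\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Blow-up for Hookean viscoelasticity]{A corrugation cascade and finite-time blow-up for planar Hookean viscoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\dot B}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\bF}{\bar F}
\newcommand{\sd}{\mathsf d}
\newcommand{\sy}{\mathsf y}
\newcommand{\sw}{\mathsf w}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
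\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We prove that two-dimensional incompressible Hookean viscoelasticity can blow up in finite time inside its critical well-posedness class. The viscosity is positive, there is no external force, and all physical compatibility conditions hold. The initial velocity is zero. The initial deformation is an area-preserving $C^1$ diffeomorphism, smooth away from one point and arbitrarily $C^1$-close to the identity, whose deformation gradient lies in $I+\B^{2/p}_{p,1}(\R^2)$ for every large finite $p$. The main obstruction is that the compatibility conditions prevent the amplification of plane waves. We use instead a quadratic effect: the mean stress of a fine corrugation creates a transverse corrugation, which is amplified when the strain is reversed. This allows us to steer the deformation of one particle through infinitely many reversals of growing size. The problem for smooth data remains open.
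\end{abstract}
\maketitle

\section{Introduction}

\subsection{The large-data problem and the compatibility obstruction}
A viscous incompressible Hookean material in the plane is governed by
\begin{equation}\label{eq:system}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=\diver(FF^\top),\\
&\partial_tF+u\cdot\nabla F=(\nabla u)F,\\
&\diver u=0,
\end{aligned}
\right.
\end{equation}
where $\nu>0$. The matrix $F$, with columns $F^{(1)},F^{(2)}$, is a deformation gradient. It is therefore subject to
\begin{equation}\label{eq:constraints}
\det F=1,\qquad \diver F^\top=0,\qquad [F^{(1)},F^{(2)}]=0,
\end{equation}
which express that $F^{-1}$ is the gradient of an area-preserving map.

Global solutions near $(0,I)$ were obtained in Sobolev spaces in \cite{LLZ,ChenZhang,LeiLiuZhou}, and in critical Besov spaces in \cite{Qian,ZhangFang}. Wang, Xin, Yang and Yuan \cite{WXYY} prove that $H^2$ solutions are global when $u_0$ is small in $L^2$, relative to a higher norm, and $F_0-I$ is small in $L^2\cap\B^{2/p}_{p,1}$, $2<p<\infty$. They also show that a planar classical solution persists while $F$ is bounded; compare \cite{CheminMasmoudi}.

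For data of any size, Guo \cite{Guo} proves the following. Let $4\le p<\infty$ and $s=2/p$. Every datum with $\diver u_0=0$ and $(u_0,F_0-I)\in\B^{s-1}_{p,1}\times\B^s_{p,1}$ has a unique local solution with
\begin{equation}\label{eq:class}
u\in C_t\B^{s-1}_{p,1}\cap L^1_t\B^{s+1}_{p,1},\qquad F-I\in C_t\B^s_{p,1},
\end{equation}
and \eqref{eq:constraints} is propagated. Global solvability for large data is a long-standing question; see \cite{HuLinLiu} and the introduction of \cite{WXYY}. We answer it negatively in the class \eqref{eq:class}, for large $p$. For $u_0=0$ the resulting picture is
\[
\begin{array}{c|c}
F_0-I&\text{behaviour}\\ \hline
\text{in }H^2,\text{ small in }L^2\cap\B^{2/p}_{p,1}&\text{global solution}\\
\text{arbitrary in }\B^{2/p}_{p,1}&\text{unique local solution}\\
\text{in }\B^{2/p}_{p,1},\text{ small in }L^2\cap L^\infty&\text{blow-up occurs for some data}
\end{array}
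\]

The conditions \eqref{eq:constraints} are the difficulty. Cascade constructions usually let the strain of coarse layers amplify a finer wave. Take $\nu=1$ and neglect inertia. A compatible plane wave over a homogeneous deformation $\bF(t)$ has the form
\[
F=\bF\bigl(I+c(t)\cos(Nk\cdot\bF^{-1}x)\,k^\perp\otimes k\bigr),\qquad |k|=1,
\]
and the equations reduce to
\begin{equation}\label{eq:obstruction}
\dot c=-|\bF^{-\top}k|^{-2}c .
\end{equation}
The velocity gradient of this wave has amplitude exactly $|c|$. It decays, whatever the history of $\bF$ may be. Our amplification mechanism is therefore nonlinear.

\subsection{The blow-up theorem}

\begin{theorem}[Finite-time blow-up]\label{thm:main}
There is $p_0\in[4,\infty)$ with the following property. For all $\nu,\varepsilon>0$ there are $T\in(0,\varepsilon)$ and an area-preserving $C^1$ diffeomorphism $Z$ of $\R^2$, smooth away from the origin and equal to the identity for $|x|\ge\varepsilon$, such that $F_0=(\nabla Z)^{-1}$ satisfies \eqref{eq:constraints} and
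\[
\|F_0-I\|_{L^\infty}\le\varepsilon,\qquad F_0-I\in\B^{2/p}_{p,1}\quad(p_0\le p<\infty).
\]
For each such $p$, the unique solution of \eqref{eq:system} in the class \eqref{eq:class} with datum $(0,F_0)$ has maximal lifespan $T$. At the origin,
\[
F(t,0)=\diag\bigl(e^{\Lambda(t)},e^{-\Lambda(t)}\bigr),\qquad
\limsup_{t\uparrow T}\Lambda(t)=+\infty,\qquad \liminf_{t\uparrow T}\Lambda(t)=-\infty .
\]
In particular, $F$ is unbounded and $\int_0^T\|\nabla u\|_{L^\infty}\,dt=\infty$.
\end{theorem}

From \cite{Guo} we use only uniqueness.

\subsection{Two consequences}

\begin{corollary}[No critical a priori bound]\label{cor:smooth}
For every $\varepsilon>0$ there are $T<\varepsilon$ and smooth solutions $(u^n,F^n)$ of \eqref{eq:system}--\eqref{eq:constraints} on $[0,T]$ with the following properties. One has $u^n(0)=0$. The functions $F^n(0)-I$ are supported in $\{|x|\le\varepsilon\}$, are bounded by $\varepsilon$, and converge in $\B^{2/p_0}_{p_0,1}$. Nevertheless $\|F^n\|_{L^\infty([0,T]\times\R^2)}\to\infty$.
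\end{corollary}

\begin{corollary}[Oldroyd--B]\label{cor:oldroyd}
The planar upper-convected Oldroyd--B system without relaxation,
\[
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla P=\diver\sigma,\qquad
\partial_t\sigma+u\cdot\nabla\sigma=(\nabla u)\sigma+\sigma(\nabla u)^\top,\qquad \diver u=0,
\]
has solutions in the class \eqref{eq:class}, with $\sigma$ in place of $F$, that blow up in finite time. One can take $u_0=0$, $\det\sigma_0=1$, and $\sigma_0$ arbitrarily close to $I$ in $L^\infty$.
\end{corollary}

\begin{remark}\label{rem:HL}
Our data satisfy the hypotheses of the weak existence theorem of Hu and Lin \cite{HuLin}, whose statement includes a uniform bound on $\|F(t)-I\|_{L^\infty}$. By Corollary~\ref{cor:smooth}, smooth solutions do not obey such a bound. The disagreement concerns the Leray projection of $\diver((F-I)(F-I)^\top)$. In Section~3 of the arXiv version of \cite{HuLin} this term is estimated by the material derivative of $u$. Here it is the term that drives the flow, at scales where inertia is negligible.
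\end{remark}

\subsection{Scope of the result and architecture of the proof}
The closest negative results that we know for models of this kind concern ill-posedness of Oldroyd--B, in $L^\infty$ \cite{ElgindiMasmoudi} and in critical Besov spaces with summability index greater than one \cite{LiYuZhu}. Theorem~\ref{thm:main} produces a singularity inside a well-posedness class and respects \eqref{eq:constraints}.

Several ideas come from the Euler equations. Accumulating strain from many scales at a symmetric hyperbolic point underlies \cite{KiselevSverak,BourgainLi,Elgindi}. The use of well-separated layers concentrating at one point follows C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Successive perturbation of exact solutions also appears in the recent unforced Euler constructions; see \cite{Zheng}. Producing a prescribed mean stress from oscillations goes back to Nash \cite{Nash} and to De Lellis and Sz\'ekelyhidi \cite{DS}. The new ingredients here are the two-stage corrugation and the control of strain reversals.

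The proof has four parts.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{Reduction.} A very small structure at the origin sees only the homogeneous deformation $F(t,0)$. It solves a Stokes problem and adds its own strain to $\dot\Lambda$.
\item \emph{Printing.} Suppose that $\Lambda$ rises to a large value $L$ and then falls, and put $h=L-\Lambda$. Near the maximum, the mean stress of a corrugation of amplitude $\eta$ tilts the stretched material by an angle of roughly $\eta^2$. During the fall, the stress of this tilt grows like $\eta^4e^{2L+2h}$.
\item \emph{Control.} The envelope of the corrugation can be chosen so that it adds a prescribed function of $h$ to $\dot h$. A change of size $\delta$ in $h$ costs at most $\delta^{3/2}$ in the critical norm of the datum.
\item \emph{Reversal.} Many such steps drive $\Lambda$ to about $-7L$ and turn it around there. The configuration in (ii) then recurs with the axes exchanged.
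\end{enumerate}
Section~\ref{sec:setting} contains the reduction and the functional tools. Section~\ref{sec:corr} constructs envelopes and corrugations. Section~\ref{sec:control} proves the control step, and Section~\ref{sec:steer} the reversal. The theorem and its corollaries follow in Section~\ref{sec:proof}. Inertia is treated in the appendix.

\section{Functional setting and reduction to a Stokes problem}\label{sec:setting}

Rescaling $t$ and $x$ by the same factor, we take $\nu=1$. We write $(\nabla u)_{ij}=\partial_ju_i$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Divergences of matrices are taken by rows. The Stokes system $-\Delta v+\nabla q=\diver S$, $\diver v=0$ is solved by $\nabla v=\K S$, where
\begin{equation}\label{eq:K}
\widehat{\K S}(\xi)=-|\xi|^{-4}\,(\xi^\perp\cdot\widehat S\xi)\ \xi^\perp\otimes\xi .
\end{equation}

\subsection{Regular solutions and cells}
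All vector fields, maps and matrix fields are \emph{symmetric}: $u(Ox)=Ou(x)$ and $F(Ox)=OF(x)O$ for $O=\diag(\pm1,\pm1)$. A symmetric vector field satisfies
\begin{equation}\label{eq:odd}
|v_i(x)|\le\|\nabla v\|_{L^\infty}|x_i|,\qquad i=1,2.
\end{equation}
Let $\mathcal D$ be the group of smooth symmetric area-preserving diffeomorphisms that equal the identity outside a compact set.

A \emph{regular solution} is a symmetric solution of \eqref{eq:system} with $(u,F-I)\in C([0,T];H^k)$ for all $k$, with $u(0)=0$, and with $F(0)=(\nabla Z)^{-1}$ for some $Z\in\mathcal D$. Its \emph{stretch} $\Lambda$ is defined by
\[
F(t,0)=\bF(t):=\diag(e^{\Lambda},e^{-\Lambda}),\qquad\text{so that}\qquad \nabla u(t,0)=A(t):=\dot\Lambda\diag(1,-1).
\]
For functions of time we use $\|f\|_*=|f(0)|+\int_0^T|\dot f|$. We write $\Var(s,t)$ for the variation of $\Lambda$ between $s$ and $t$.

Given $\Lambda$, consider
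\begin{equation}\label{eq:model}
\partial_tG+(Ax+v)\cdot\nabla G=(A+\nabla v)G,\qquad \nabla v=\K S,\qquad S=GG^\top-\bF^2,
\end{equation}
with $v(t,0)=0$. Let $\X^k=\{f:\langle x\rangle^{1/4}f\in H^k\}$. The operator $\K$ is bounded on $\X^k$, because $\langle x\rangle^{1/2}$ is an $A_2$ weight.

\begin{definition}[Cell]
A \emph{cell} is a symmetric solution of \eqref{eq:model} with $G-\bF\in C([0,T];\X^k)$ for all $k$, such that $G(t_0)=(\nabla Z)^{-1}\bF(t_0)$ for some $t_0$ and some $Z\in\mathcal D$. Its \emph{output} is $\lambda(t)=\log G_{11}(t,0)-\Lambda(t)$. Thus $\dot\lambda=\partial_1v_1(t,0)$.
\end{definition}

\begin{proposition}[Insertion of a cell]\label{prop:insert}
Let $(u,F)$ be a regular solution, $G$ a cell for its stretch, and $\vartheta>0$. For all small $\ell>0$ there is a regular solution $(u^+,F^+)$ on $[0,T]$ with $F^+(0)=F(0)$ for $|x|\ge\vartheta$ and
\[
\|(F^+-F)(\cdot,\ell\,\cdot)-(G-\bF)\|_{L^\infty_TH^3}+\|(\nabla u^+-\nabla u)(\cdot,\ell\,\cdot)-\nabla v\|_{L^2_TH^3}\le\vartheta .
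\]
If $t_0=0$ and $F(0)=I$ for $|x|\le\vartheta$, then $F^+(0)=G(0,\cdot/\ell)$ on that ball.
\end{proposition}

The proof is in Appendix~\ref{sec:app}. In particular, $\|\Lambda^+-\Lambda-\lambda\|_*$ can be made as small as we wish.

\subsection{A norm adapted to exponential distortion}
From now on $\theta>0$ is a small absolute constant, and $L$ is large in terms of $\theta$. Constants $c,C$ depend on neither. Put
\[
\|f\|=\|f\|_{C^{1/L}}+\|f\|_{L^L},\qquad \|f\|_{C^{1/L}}=\|f\|_{L^\infty}+\sup_{x\ne x'}\frac{|f(x)-f(x')|}{|x-x'|^{1/L}},
\]
summing over entries for vectors and matrices. For functions of $x$, the notation $O(\cdot)$ refers to $\|\cdot\|$.

\begin{lemma}[Products, multipliers and interpolation]\label{lem:norm}
Let $m$ be a fixed multiplier, homogeneous of degree zero and smooth off the origin.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|fg\|\le\|f\|_{C^{1/L}}\|g\|$. Composition with an area-preserving map of Lipschitz constant at most $e^{CL}$ increases the norm by a factor at most $e^C$.
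\item $\|m(D)f\|\le CL\|f\|$.
\item If $\|f\|_{L^\infty}\le s$, $s\ge e^{-CL}$ and $\|\nabla f\|_{L^\infty}+\|f\|_{L^2}\le e^{CL}$, then $\|f\|\le C's$.
\item $\|m(D)(ge^{ik\cdot x})-m(k)ge^{ik\cdot x}\|_{L^\infty}\le C|k|^{-1}\|\widehat{\nabla g}\|_{L^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. The classical singular integral bounds on $L^L$ and on the H\"older seminorm of order $1/L$ have constants $CL$. Splitting the kernel at radius one gives the supremum bound in (ii). For (iii), bound the seminorm by $2\|f\|_{L^\infty}^{1-1/L}\|\nabla f\|_{L^\infty}^{1/L}$ and the $L^L$ norm by $\|f\|_{L^\infty}^{1-2/L}\|f\|_{L^2}^{2/L}$. Part (iv) follows from $|m(k+\xi)-m(k)|\le C|\xi|/|k|$.
\end{proof}

\begin{lemma}[Piola commutator]\label{lem:piola}
Let $Y$ be a smooth area-preserving diffeomorphism, and suppose that $E=\nabla Y-I$ has $\|E\|\le1$. For $S\in H^3$,
\[
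\|(\K S)\circ Y-\K(S\circ Y)\|\le CL^2\|E\|\|S\| .
\]
\end{lemma}

\begin{proof}
The Stokes solution satisfies $\diver(\nabla v+S-qI)=0$ and $\|\nabla v\|+\|q\|\le CL\|S\|$. By the Piola identity,
\[
\diver\bigl(((\nabla v+S-qI)\circ Y)(I+\operatorname{cof}E)\bigr)=0 .
\]
Also $\nabla(v\circ Y)=((\nabla v)\circ Y)(I+E)$. Hence $v\circ Y$ solves the flat Stokes system with stress $S\circ Y+O(L\|E\|\|S\|)$ and divergence $O(L\|E\|\|S\|)$. Apply Lemma~\ref{lem:norm}(ii).
\end{proof}

\begin{lemma}[Solvability]\label{lem:solve}
Problem \eqref{eq:model} is locally solvable in $\bF+\bigcap_k\X^k$, in both time directions. The solution persists as long as
\[
\int\bigl(|\dot\Lambda|+\|\nabla v\|_{L^\infty}+\|G\|_{L^\infty}^2\bigr)\,dt
\]
is finite. If this integral is at most $CL$, then $\|G-\bF\|_{H^2}$ grows by a factor at most $e^{C'L}$.
\end{lemma}

\begin{proof}
The velocity gradient is an order-zero function of $G$, so the usual iteration for transport equations applies in either direction \cite[Chapter~3]{BCD}. Since $\|\nabla v\|_{H^k}\le C_k\|G\|_{L^\infty}\|G-\bF\|_{H^k}$, the tame product and commutator estimates give
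\[
\Bigl|\frac d{dt}\|G-\bF\|_{H^k}\Bigr|\le C_k\bigl(|\dot\Lambda|+\|\nabla v\|_{L^\infty}+\|G\|_{L^\infty}^2\bigr)\|G-\bF\|_{H^k}.
\]
Given these bounds, the estimates in $\X^k$ are linear, because $|Ax+v|/\langle x\rangle$ is bounded.
\end{proof}

\section{Envelopes and corrugations}\label{sec:corr}

In this section and the next we assume
\begin{equation}\label{eq:A1}
\|\Lambda\|_*\le20L,\qquad \int_0^Te^{2|\Lambda|}\,dt\le\theta^9,
\end{equation}
and we put $h=L-\Lambda$. A function of the label $y$ is regarded as a function of $(t,x)$ through $y=\bF(t)^{-1}x$.

\subsection{The envelope}
Fix a smooth even $b:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\varrho$ be a real function supported in $[-20L,20L]$ with $\|\varrho\|_{L^1}\le1$. Define
\[
\Gamma_s(y)=\exp\bigl(-e^{2(L-s)}y_1^2-e^{-2(L-s)}y_2^2\bigr),\qquad
\zeta_j(y_j)=b(e^{-100jL}y_j)-b(e^{100jL}y_j),
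\]
\[
\psi(y)=\tfrac14\zeta_1(y_1)\zeta_2(y_2)\Bigl(2-\int\Gamma_s(y)\varrho(s)\,ds\Bigr)^{1/2}.
\]
The function $\psi$ is even in each variable and vanishes near both axes. It satisfies $0\le\psi\le1/2$ and $|y_j\partial_j\psi|\le C$. Put $\varrho^\sharp=e^{-2|\cdot|}*|\varrho|$.

\begin{lemma}[Strain of the envelope]\label{lem:envelope}
The field $W=\K(\psi^2e_2\otimes e_2)$ satisfies
\[
\bigl|W_{11}(t,0)+\tfrac1{128}(\sech^2*\varrho)(h)\bigr|\le e^{-30L},\qquad \|W\|\le CL\varrho^\sharp(h)+Ce^{-30L}.
\]
\end{lemma}

\begin{proof}
Let $f,g$ range over a bounded set of Schwartz functions. Put $\Xi=f(x_1/l_1)g(x_2/l_2)$ and $r=\min(l_1/l_2,l_2/l_1)$. On diagonal stresses the symbol \eqref{eq:K} is bounded by $C|\xi_1\xi_2|/|\xi|^2$. Integration in $\xi$ gives
\begin{equation}\label{eq:aspect}
\|\K(\Xi\,e_j\otimes e_j)\|_{L^\infty}\le Cr(1+|\log r|).
\end{equation}
Each $\zeta_j^2$ is a difference of two fixed bumps, dilated to the scales $e^{\pm100jL}$. Expand $\psi^2$ accordingly. Apart from super-exponentially small Gaussian tails, the result is $-\frac1{16}\int\Gamma_s\varrho\,ds$ plus averages of products whose two scales in $y$ differ by a factor at least $e^{79L}$. For these products $r\le e^{-39L}$. For $\Gamma_s$ one has $r=e^{-2|h-s|}$. The second assertion follows from \eqref{eq:aspect} and Lemma~\ref{lem:norm}(iii).

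For the first, put $z=h-s$, so that $\Gamma_s=\exp(-e^{2z}x_1^2-e^{-2z}x_2^2)$. The relevant symbol is $\xi_1^2\xi_2^2/|\xi|^4$, and
\[
\K(\Gamma_se_2\otimes e_2)_{11}(0)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos^2\phi\sin^2\phi\;d\phi}{(e^{2z}\cos^2\phi+e^{-2z}\sin^2\phi)^2}=\frac18\sech^2z .\qedhere
\]
\end{proof}

\subsection{A relaxing corrugation}
Fix $t_0\in[0,T]$ and $e^{-CL}\le\eta\le1/L$. We call an error \emph{negligible} if it is $O(\eta^3e^{-100L})$. Let $\chi(y)$ be smooth, odd in $y_1$ and even in $y_2$, with $|\chi|\le2$. Assume that the radius of its support and its derivatives up to order ten are bounded by $e^{CL}$.

Let $N=e^{C_2L}$, with $C_2$ large in terms of the preceding constants. Let $\Phi_r$ be the flow of
\[
\Upsilon=\nabla^\perp\bigl(\eta N^{-2}\chi\sin(Ny_2)\bigr).
\]
Solve $\dot r=-e^{-2\Lambda}r$ with $r(t_0)=1$, so that $1/2\le r\le2$. Set
\[
G^a=\bF\,(\nabla\Phi_r\circ\Phi_r^{-1})(y),\qquad v^a=\dot r\,\bF\Upsilon(y),\qquad S^a=G^a(G^a)^\top-\bF^2 .
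\]
The pair $(v^a,G^a)$ solves the transport equation in \eqref{eq:model} exactly. The matrix $G^a(t_0)$ has the form required of a cell.

\begin{lemma}[Mean stress of a corrugation]\label{lem:corr}
One has
\[
\|G^a-\bF\|\le C\eta e^{|\Lambda|},\qquad \|S^a\|+\|\nabla v^a\|\le C\eta e^{2|\Lambda|},\qquad \|v^a\|\le e^{CL}/N,
\]
with the last exponent $C$ independent of $C_2$. Up to a negligible error,
\begin{equation}\label{eq:residual}
\K S^a-\nabla v^a=\tfrac12\eta^2r^2e^{2\Lambda}\K(\chi^2e_1\otimes e_1).
\end{equation}
\end{lemma}

\begin{proof}
Put $g=\eta\chi\sin(Ny_2)$. In the variable $y$, both $\nabla\Upsilon-g\,e_1\otimes e_2$ and $\Upsilon\cdot\nabla g$ are bounded by $e^{CL}/N$. For the second, note that $\Upsilon_2$ carries the factor $N^{-2}$. The matrix $M=\nabla\Phi_r\circ\Phi_r^{-1}$ solves $\partial_rM+\Upsilon\cdot\nabla M=(\nabla\Upsilon)M$, with $M=I$ at $r=0$. Hence $M=I+rg\,e_1\otimes e_2+O(e^{CL}/N)$, where Lemma~\ref{lem:norm}(iii) upgrades the supremum bound. With errors of the same type,
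\[
\nabla v^a=-rg\,e_1\otimes e_2,\qquad S^a=rg(e_1\otimes e_2+e_2\otimes e_1)+r^2g^2e^{2\Lambda}e_1\otimes e_1 .
\]
At $\xi=\pm e_2$ the symbol \eqref{eq:K} sends $S$ to $-S_{12}e_1\otimes e_2$. Insert $g^2=\frac12\eta^2\chi^2(1-\cos2Ny_2)$ and use Lemma~\ref{lem:norm}(iii)--(iv).
\end{proof}

Let $G$ solve \eqref{eq:model} with $G(t_0)=G^a(t_0)$. Let $X$ and $X^a$ be the flows of $Ax+v$ and $Ax+v^a$ from time $t_0$. Put
\[
Y=X\circ(X^a)^{-1},\qquad E=\nabla Y-I,\qquad D_t^a=\partial_t+(Ax+v^a)\cdot\nabla .
\]
Then $E(t_0)=0$ and $G\circ Y=(I+E)G^a$.

\begin{lemma}[Error equation]\label{lem:error}
While $\|E\|\le1/L$, one has $\|S\|\le Ce^{2|\Lambda|}(\eta+\|E\|)$, the solution persists, and
\begin{equation}\label{eq:E}
(\nabla v)\circ Y-\nabla v^a=\mathcal B+O(\mathcal R),\qquad D^a_tE=[A,E]+\mathcal B+O(\mathcal R),
\end{equation}
where
\[
\mathcal B=\K(E\bF^2+\bF^2E^\top)+\K S^a-\nabla v^a,\qquad \mathcal R=L^2e^{2|\Lambda|}\|E\|(\eta+\|E\|).
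\]
Moreover, if $E'(t_0)=0$ and $\|D_t^aE'-[A,E']\|\le CLe^{2|\Lambda|}\|E'\|+f(t)$, then
\begin{equation}\label{eq:gronwall}
\|E'(t)\|\le Ce^{C\theta^9L}\Bigl|\int_{t_0}^te^{2\Var(s,t)}f(s)\,ds\Bigr| .
\end{equation}
\end{lemma}

\begin{proof}
Expanding $G\circ Y=(I+E)G^a$ gives
\[
S\circ Y=S^a+E\bF^2+\bF^2E^\top+O(L^{-2}\mathcal R).
\]
This bounds $S$, and Lemma~\ref{lem:solve} gives persistence. Lemma~\ref{lem:piola} gives the first identity in \eqref{eq:E}. Differentiating $D_t^aY=AY+v\circ Y$ yields
\[
D_t^aE=[A,E]+((\nabla v)\circ Y)(I+E)-(I+E)\nabla v^a,
\]
which gives the second. For \eqref{eq:gronwall}, compose with $X^a$, whose bi-Lipschitz constant is at most $Ce^{40L}$. The commutator multiplies each entry by $0$ or $\pm2\dot\Lambda$. Now use Gronwall's lemma and \eqref{eq:A1}.
\end{proof}

\section{Cells with prescribed output}\label{sec:control}

Fix $0\le t_0\le t_1<T$ and set
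\[
\delta\in\{e^{-\theta^4L},e^{-\theta L}\},\qquad \sd=\theta\log\frac1\delta,\qquad \kappa=e^{-\theta^8L},\qquad J=\int_{t_1}^Te^{2h}\,dt .
\]
In this section $f\lesssim g$ means $f\le e^{C\sd}g=\delta^{-C\theta}g$. This factor absorbs powers of $L$ and the factor $e^{C\theta^9L}$. In addition to \eqref{eq:A1}, assume
\begin{equation}\label{eq:A2}
\int_{t_1}^Te^{2|\Lambda|}\,dt+\sup_{t_1\le t\le T}(T-t)e^{2|\Lambda(t)|}\le\kappa,
\end{equation}
and one of the following alternatives.
\begin{enumerate}
\item[(P)] \emph{Printing case.} One has $|h|\le3$ on $[t_1,t_1+e^{-2L-\sd}]\subset[t_1,T]$, and
\[
|\Lambda(0)|+\Var(0,t_0)\le\frac L2,\qquad \int_{t_0}^{t_1}(\dot h)_++\int_{t_1}^T(\dot h)_-\le\sd,\qquad e^{2L}J\ge\delta^{-8}.
\]
In this case put $\delta_*=\delta$.
\item[(I)] \emph{Initial case.} One has $t_0=t_1=0$, $T=e^{-7L/2}$, and $F(0)=I$ near the origin. In this case put $\delta_*=e^{-400L}$.
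\end{enumerate}

\begin{proposition}[Output of a cell]\label{prop:cell}
Let $\varrho$ be as in Section~\ref{sec:corr}, and let $\delta_*\le\mu J\le e^{2\sd}\delta_*$. There is a cell whose output satisfies
\begin{multline}\label{eq:output}
|\lambda(0)|+\int_0^T\Bigl|\dot\lambda+\frac\mu{128}e^{2h}(\sech^2*\varrho)(h)\mathbf 1_{t>t_1}\Bigr|\,dt\\
\le\delta^{1/4}\mu J+CL^2\kappa\int_{t_1}^T\mu e^{2h}\varrho^\sharp(h)\,dt .
\end{multline}
In case \textup{(P)}, for $t\le t_1$,
\begin{equation}\label{eq:cheap}
\|G-\bF\|_{L^\infty}+\|\nabla v\|_{L^\infty}\le CL\delta^2e^{2|\Lambda|},\qquad \|G-\bF\|_{H^2}+\|\nabla v\|_{H^2}\le e^{CL}.
\end{equation}
In case \textup{(I)}, $G(0)=I$ near the origin and $\|G(0)-I\|_{L^\infty}\le e^{-L}$.
\end{proposition}

Both cases use one elementary bound. Put $U(t,s)=\bF(t)\bF(s)^{-1}$. Since
\[
|\Lambda(t)-\Lambda(s)|+|\Lambda(t)+\Lambda(s)|=2\max(|\Lambda(s)|,|\Lambda(t)|),
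\]
assumption \eqref{eq:A2} gives, for $s\ge t_1$,
\begin{equation}\label{eq:damping}
|U(t,s)|\,|\bF(s)\bF(t)|\le C\bigl(e^{2|\Lambda(s)|}+e^{2|\Lambda(t)|}\bigr),\qquad
\int_s^T|U(t,s)|\,|\bF(s)\bF(t)|\,dt\le C\kappa .
\end{equation}

\subsection{The printing case}

\begin{proof}[Proof of Proposition~\ref{prop:cell} in case \textup{(P)}]
\emph{Step 1: choice of the corrugation.} Let $n=e^{C_1L}$, where $C_1$ is a large absolute constant chosen before $C_2$. Define
\[
\varphi=n(e^L|y_1|+e^{-L}|y_2|),\qquad \Pi=\psi\cos\varphi,\qquad \chi=\chi_0\sqrt{1+\Pi},
\]
\[
\chi_0=\sgn(y_1)\bigl(b(e^{-101L}y_1)-b(e^{101L}y_1)\bigr)b(y_2/n).
\]
These cutoffs make $\Pi$ and $\chi$ smooth, and $\chi^2=\chi_0^2+\Pi$. Formulas involving $\varphi$ are written for the part of $\psi$ in the first quadrant and extended by symmetry. There $\nabla_x\varphi=n\omega$, with $\omega=(e^h,e^{-h})$.

Let $k(t)$ solve
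\begin{equation}\label{eq:k}
\dot k=-\frac{|\bF\omega|^2}{|\omega|^2}k+\frac{r^2e^{2\Lambda}}{2|\omega|^4},\qquad k(t_0)=0 .
\end{equation}
The source is positive and the damping has integral at most $\theta^9$. Hence (P) gives $1\lesssim k(t)\le1$ for $t\ge t_1+e^{-2L-\sd}$.

Define $\alpha>0$ by $\mu=\frac12\alpha^2e^{2L}$. From $\delta^{-8}e^{-2L}\le J\le e^{2L}$ we get
\[
\delta^{1/2}e^{-2L}\le\alpha\le\delta^{17/4}.
\]
By \eqref{eq:A2}, $(T-t_1)e^{2L}\le1$. Therefore $\delta\le\mu J\le\alpha^2\max_{[t_1,T]}e^{2h}$, and there is a first time $t_2>t_1$ at which
\[
\alpha e^{2h(t_2)}=\delta^{1/2}.
\]
Write $h_2=h(t_2)$ and $\Lambda_2=\Lambda(t_2)$. Then $\Lambda\ge0$ on $[t_1,t_2]$, and
\begin{equation}\label{eq:t2}
e^{-2h_2}\le\delta^3,\qquad \mu e^{2h_2}=\tfrac12\delta e^{2\Lambda_2},\qquad (T-t_1)\delta^{1/2}e^{2\Lambda_2}\le\alpha\le\delta^4 .
\end{equation}
In particular $t_2>t_1+e^{-2L-\sd}$. Choose $\eta$ by $\eta^2k(t_2)=\alpha$, so that $e^{-2L}\le\eta\le\delta^2$. Let $G$ be the solution considered in Lemma~\ref{lem:error}.

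\emph{Step 2: the interval $[0,t_2]$.} By \eqref{eq:aspect}, the contribution of $\chi_0^2$ to \eqref{eq:residual} is negligible when $C_1$ is large. By Lemma~\ref{lem:norm}(iii)--(iv), up to a negligible error,
\begin{equation}\label{eq:source}
\K S^a-\nabla v^a=\frac{\eta^2r^2e^{2\Lambda}}{2|\omega|^4}\,\Pi\,\omega^\perp\otimes\omega=O\bigl(\eta^2e^{2\Lambda-2|h|}\bigr).
\end{equation}
Define a weight $\sw$ to be $1$ on $[0,t_0)$, $e^{-2h}$ on $[t_0,t_1)$, and $e^{2h}$ on $[t_1,t_2]$. By (P),
\[
e^{2\Var(s,t)}\lesssim\frac{\sw(t)}{\sw(s)}\quad(t_0\le s\le t\le t_2),\qquad \int_0^{t_2}e^{2|\Lambda|}\sw\,dt\lesssim1,\qquad \eta^2\sw\lesssim\delta^{1/2}.
\]
For the integral, note that $e^{2|\Lambda|}\sw=e^{2L}$ on $[t_1,t_2]$. For $s,t\le t_0$ we have $e^{2\Var(s,t)-2|h(s)|}\le1$.

While $\|E\|\le1/L$, one has $\mathcal R\le2Le^{2|\Lambda|}\|E\|$. Thus \eqref{eq:gronwall}, applied in both time directions with the source \eqref{eq:source}, gives
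\begin{equation}\label{eq:Ebound}
\|E\|\lesssim\eta^2\sw .
\end{equation}
This improves the bound $1/L$. The solution therefore exists on $[0,t_2]$, and
\begin{equation}\label{eq:early}
|\lambda(0)|+\int_0^{t_2}\|\nabla v\|\,dt+\int_{t_1}^{t_2}\mu e^{2h}\,dt\lesssim\delta^2 .
\end{equation}
For $t\le t_1$ we have $\|E\|\le\eta$. Together with Lemma~\ref{lem:solve}, this proves \eqref{eq:cheap}.

Next put $E^1=\eta^2k\,\Pi\,\omega^\perp\otimes\omega$. We have $\dot\omega=-A\omega$ and $\dot\omega^\perp=A\omega^\perp$. The term $v^a\cdot\nabla E^1$ is negligible. By \eqref{eq:K}, up to a negligible error,
\[
\K\bigl(E^1\bF^2+\bF^2(E^1)^\top\bigr)=-\frac{|\bF\omega|^2}{|\omega|^2}E^1 .
\]
Hence \eqref{eq:k} and \eqref{eq:source} show that $E^1$ solves the second equation of \eqref{eq:E}, with a negligible error in place of $O(\mathcal R)$. Apply \eqref{eq:gronwall} to $E-E^1$, using $\mathcal R\lesssim\eta^2\sw\,e^{2|\Lambda|}(\eta+\eta^2\sw)$. We obtain $\|E-E^1\|\lesssim\eta^3\sw$ on $[t_0,t_2]$. In particular,
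\[
\|E(t_2)-\delta^{1/2}\Pi\,e_2\otimes e_1\|\lesssim\delta^{5/2}.
\]
Insert this into $S\circ Y=(I+E)(\bF^2+S^a)(I+E)^\top-\bF^2$ and use \eqref{eq:t2}. At time $t_2$,
\begin{equation}\label{eq:printed}
\|S\|\lesssim\delta^{1/2}e^{2\Lambda_2}=2\delta^{-1/2}\mu e^{2h_2},\qquad
\|S_{22}\circ Y-2\mu e^{2h_2}\Pi^2\|\lesssim\delta\mu e^{2h_2}.
\end{equation}

\emph{Step 3: the stress after $t_2$.} Put $V(t)=\int_{t_2}^t\|\nabla v\|$, and work on an interval where $V\le\delta^{7/8}$. By (P), $|U(t,s)|\lesssim e^{h(t)-h(s)}$ for $t_2\le s\le t$. Along the trajectories of $Ax+v$ we have $S=S^0+S^1+S^2$, where
\begin{align*}
S^0(t)&=U(t,t_2)S(t_2)U(t,t_2),\\
S^1(t)&=\int_{t_2}^tU(t,s)\bigl(\nabla v\,\bF^2+\bF^2\nabla v^\top\bigr)(s)\,U(t,s)\,ds,\\
S^2(t)&=\int_{t_2}^tU(t,s)\bigl(\nabla v\,S+S\nabla v^\top\bigr)(s)\,U(t,s)\,ds .
\end{align*}
The flow changes our norms by bounded factors, by Lemma~\ref{lem:norm}(i).

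For $t_2\le s\le t$, \eqref{eq:t2} gives $e^{2|\Lambda(s)|}\lesssim\delta^{-1}\mu e^{2h(t)}$. Hence \eqref{eq:damping} yields
\[
\|S^1\|\lesssim\delta^{-1/8}\mu e^{2h},\qquad \int_{t_2}^t\|S^1\|\le C\kappa V(t).
\]
From \eqref{eq:printed} and Gronwall's lemma we then get
\[
\|S\|\lesssim\delta^{-1/2}\mu e^{2h},\qquad \|S^2\|\lesssim\delta^{3/8}\mu e^{2h}.
\]
Let $\sy(t,x)$ be transported by $Ax+v$, with $\sy(t_2)=\bF(t_2)^{-1}Y(t_2)^{-1}$. Then
\[
\|S^0_{22}-2\mu e^{2h}\,\Pi^2\circ\sy\|\lesssim\delta\mu e^{2h}.
\]
The other entries of $S^0$ are $\lesssim\delta^{1/2}e^{2\Lambda_2}$ in norm. By \eqref{eq:t2}, their time integrals are $\lesssim\delta^4$.

\emph{Step 4: averaging.} We claim that
\begin{equation}\label{eq:average}
\bigl\|\K\bigl(2(\Pi^2\circ\sy)e_2\otimes e_2\bigr)-W\bigr\|\lesssim\delta^{1/2}.
\end{equation}
Write $g=\psi^2\circ\sy$ and $\phi=\varphi\circ\sy$, so that $2\Pi^2\circ\sy=g+g\cos2\phi$. Apply \eqref{eq:odd} to $Y(t_2)-\mathrm{id}$ and to $v$. It shows that each $\sy_j$ equals $(\bF^{-1}x)_j$ up to a relative error $\lesssim\delta^{1/2}$. Since $|y_j\partial_j\psi|\le C$, Lemma~\ref{lem:norm}(iii) gives $\|g-\psi^2\|\lesssim\delta^{1/2}$.

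For the oscillating part we treat the first quadrant, extending $\varphi$ linearly to the plane. Put $\beta=n^{-1}e^{-h}\nabla^\perp\phi$. At time $t_2$ this is $(e^{-h_2}(I+E)\omega^\perp)\circ Y^{-1}$. Along trajectories it solves
\[
\dot\beta=\diag(-2\dot h,0)\beta+(\nabla v)\beta .
\]
Therefore $\|\beta-e_2\|_{C^{1/L}}\lesssim\delta^{1/2}$. The identity
\[
\diver(g\cos2\phi\,\nabla^\perp\phi)=-\tfrac12\diver(\sin2\phi\,\nabla^\perp g)
\]
shows that $\partial_2(g\cos2\phi)=\diver z$, where
\[
z=(e_2-\beta)g\cos2\phi-\frac{\sin2\phi}{2ne^h}\nabla^\perp g .
\]
The transport equation for $\nabla^\perp g$ gives $\|\nabla g\|\le e^{CL}$, with an exponent independent of $C_1$ and $C_2$. Thus $\|z\|\lesssim\delta^{1/2}$. Since $\K$ depends only on the divergence of its argument,
\[
\K(g\cos2\phi\,e_2\otimes e_2)=\K(e_2\otimes z).
\]
This proves \eqref{eq:average}.

Combining Steps 3 and 4 with $\mu J\lesssim\delta$, we find, for small $\theta$,
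\[
\int_{t_2}^t\|\nabla v-\mu e^{2h}W\|\le\delta^{4/3}+CL\kappa V(t).
\]
Since $L\kappa$ is small, it follows that
\[
V(t)\le2\delta^{4/3}+2\int_{t_2}^T\mu e^{2h}\|W\|\lesssim\delta .
\]
This improves the bound $\delta^{7/8}$, so Lemma~\ref{lem:solve} extends the solution to $T$. The last two displays, \eqref{eq:early} and Lemma~\ref{lem:envelope} give \eqref{eq:output}.
\end{proof}

\subsection{The initial case}

\begin{proof}[Proof of Proposition~\ref{prop:cell} in case \textup{(I)}]
Use the corrugation of Section~\ref{sec:corr} with the axes exchanged, with $\chi=\sgn(y_2)\psi$ and $\eta^2=2\mu e^{2L}$. Since $\mu J=\frac12\eta^2\int_0^Te^{-2\Lambda}$ and this integral lies in $[e^{-44L},1]$, we have $e^{-200L}\le\eta\le e^{-177L}$. Now $|r-1|\le\kappa$, and \eqref{eq:residual} reads
\[
\K S^a-\nabla v^a=r^2\mu e^{2h}W
\]
up to a negligible error. By \eqref{eq:gronwall}, the solution exists on $[0,T]$ with $\|E\|\le\eta^2e^{41L}$. Hence $\int_0^T\mathcal R\le\eta^3e^{42L}$.

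Along the trajectories of $Ax+v^a$,
\[
E(t)\bF(t)^2=\int_0^tU(t,s)\bigl(\mathcal B+O(\mathcal R)\bigr)(s)\,\bF(s)\bF(t)\,ds .
\]
By \eqref{eq:damping},
\[
\int_0^T\|\mathcal B-r^2\mu e^{2h}W\|\le CL\kappa\int_0^T\|\mathcal B\|+\eta^3e^{43L}.
\]
The last term is at most $e^{-30L}\mu J$. Absorbing $\int\|\mathcal B\|$ gives
\[
\int_0^T\|\mathcal B-\mu e^{2h}W\|\le CL\kappa\int_0^T\mu e^{2h}\|W\|+2e^{-30L}\mu J .
\]
Near the origin $v^a=0$ and $G(0)=I$. Thus $\lambda(0)=0$, and \eqref{eq:output} follows from \eqref{eq:E} and Lemma~\ref{lem:envelope}. Finally $\|G(0)-I\|_{L^\infty}\le C\eta$.
\end{proof}

\subsection{One control step}
Let $\gamma$ be the centred Gaussian density of variance $L^{-1/2}$. For $a\in[0,10L]$ put
\[
m_a(s)=\min(1,e^{3(s-a)}),\qquad \cI=\int_{t_1}^Tm_a(h)\,dt .
\]

\begin{proposition}[Control step]\label{prop:step}
There is $p_0\ge4$, depending only on $\theta$, for which the following holds. Let a regular solution satisfy \eqref{eq:A1}, \eqref{eq:A2}, one of \textup{(P)} and \textup{(I)}, and
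\begin{equation}\label{eq:range}
\int_{t_1}^Te^{2(h-a)}\,dt\le e^{\sd}\cI .
\end{equation}
Let $f$ be measurable with $|f|\le m_a$, and put $w=f*\gamma$. Then there is a regular solution $(u^+,F^+)$ on $[0,T]$ such that $h^+=L-\Lambda^+$ satisfies
\begin{equation}\label{eq:step}
\Bigl\|h^+-h-\frac{\delta_*}{\cI}\int_0^{\,\cdot}w(h(s))\mathbf 1_{s>t_1}\,ds\Bigr\|_*\le\delta_*L^{-10}.
\end{equation}
Its datum differs from $F(0)$ only in a ball about the origin, which can be taken arbitrarily small. In case \textup{(P)}, for $t\le t_1$,
\begin{equation}\label{eq:cost}
\|F^+-F\|_{C([0,t];\B^{2/p_0}_{p_0,1})}+\|\nabla u^+-\nabla u\|_{L^1(0,t;\B^{2/p_0}_{p_0,1})}\le\delta^{3/2}\max_{[0,t]}e^{2|\Lambda|}.
\end{equation}
In case \textup{(I)}, $F^+(0)=I$ near the origin and $\|F^+(0)-I\|_{L^\infty}\le\max(e^{-L},\|F(0)-I\|_{L^\infty})$.
\end{proposition}

\begin{proof}
The function $g(s)=e^{-2(s-a)}w(s)$ is entire, and $|w(s+iy)|\le2e^{y^2\sqrt L/2}m_a(s)$. Define
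\[
\varrho_0(s)=\frac{e^{-2\sqrt L}}{2\pi}\int_{-\pi/2}^{\pi/2}g(s+iy)\,dy .
\]
This function is real, and
\[
|\varrho_0(s)|\le\tfrac12e^{-2(s-a)}m_a(s)\le\tfrac12e^{-|s-a|}.
\]
The Fourier transform of $\sech^2$ is $\pi\xi/\sinh(\pi\xi/2)$, so $\sech^2*\varrho_0=e^{-2\sqrt L}g$. Let $\varrho$ be the restriction of $\varrho_0$ to $[-20L,20L]$. The discarded part has $L^1$ norm at most $e^{-10L}$.

Choose $\mu=128e^{2\sqrt L-2a}\delta_*/\cI$. Since $m_a(s)\le e^{2(s-a)}$, condition \eqref{eq:range} gives $\delta_*\le\mu J\le e^{2\sd}\delta_*$. Moreover,
\[
e^{2(h-a)}\varrho^\sharp(h)\le\int\min(1,e^{4(h-s)})m_a(s)\,ds\le CLm_a(h).
\]
By Proposition~\ref{prop:cell}, $-\lambda$ equals the integral term in \eqref{eq:step}, up to an error in $\|\cdot\|_*$ of at most
\[
\bigl(2\delta^{1/4}e^{2\sd}+CL^3e^{2\sqrt L}\kappa\bigr)\delta_*\le\tfrac12\delta_*L^{-10}.
\]
Insert the cell by Proposition~\ref{prop:insert}, with $\vartheta$ small. This proves \eqref{eq:step} and the assertions on the datum.

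Interpolating each dyadic block between $L^2$ and $L^\infty$ gives
\[
\|\cdot\|_{\B^{2/p}_{p,1}}\le C_p\|\cdot\|_{L^\infty}^{1-2/p}\|\cdot\|_{H^2}^{2/p}.
\]
The left side is dilation invariant up to constants. Since $\delta\le e^{-\theta^4L}$, estimate \eqref{eq:cheap} implies \eqref{eq:cost} when $p_0$ is a large multiple of $\theta^{-4}$.
\end{proof}

\section{Steering the stretch through a reversal}\label{sec:steer}

\begin{definition}[Level]\label{def:level}
A regular solution is \emph{at level $L$}, with times $0\le t_0<t_1<T$ and $\tau=T-t_1$, if the following hold after a possible exchange of the axes.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $\Lambda(t_1)=L$, $\ |\Lambda(0)|+\Var(0,t_0)\le2L/5$, and $\int_{t_0}^{t_1}(\dot h)_+\le\theta^6L$.
\item For some $D\in[\theta^3L/20,\theta^3L]$, the function $h(t)-D(t-t_1)/\tau$ has variation at most $1$ on $[t_1,T]$.
\item $e^{-\theta^6L}\le\tau e^{2L}\le e^{-2\theta^8L}$.
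\end{enumerate}
Its \emph{defect} is $\mathfrak e=\Var(T-\tau L^{-2},T)+\int_0^{t_1}e^{2|\Lambda|}\,dt$.
\end{definition}

The \emph{rest state} with parameter $L$ is $(u,F)=(0,I)$ on $[0,T]$, where $T=e^{-7L/2}$. For it we set $t_0=t_1=0$, $D=0$ and $\mathfrak e=0$.

\begin{proposition}[Reversal]\label{prop:reversal}
Start from the rest state, or from a solution at level $L$ with $\mathfrak e\le\theta^9/2$. Three phases, each of at most $L^2/\delta_*$ control steps, lead to a solution at a level $L'\in[6L,8L]$, with the axes exchanged. Its times satisfy $t_0'=t_1<t_1'$, and its defect is at most $\mathfrak e+C/L$. Throughout, the stretch changes by at most $1/L$ on $[0,t_1]$. The steps are of type \textup{(I)} for the rest state and of type \textup{(P)} otherwise.
\end{proposition}

\begin{proof}
Put $R=\theta^3L$, and let $h_0$ be the starting path. We argue by induction on the steps. We first describe the path after any number of steps, and then check that this description permits the next step. The errors in \eqref{eq:step} sum to $O(L^{-8})$ in $\|\cdot\|_*$, and they are the only change on $[0,t_1]$.

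\emph{Phase 1: acceleration.} Take $\delta=e^{-\theta^4L}$. At each step choose $a=1+\max_{[t_1,T]}h$ and $f=e^{-9/(2\sqrt L)}m_a$. Then $w(h)=e^{3(h-a)}(1+O(e^{-\sqrt L/4}))$ on $[t_1,T]$. With $Q(t)=\int_{t_1}^te^{3h}$, one step gives
\[
h^+=h+\delta_*\frac Q{Q(T)}+O(\delta_*L^{-10}),\qquad
\log Q^+=\log Q+\frac32\delta_*\frac Q{Q(T)}+O(\delta_*L^{-10}).
\]
Thus $3h-2\log Q$ is conserved up to $O(L^{-8})$. This is a discrete form of the classical integral of Liouville's equation $\partial_\varsigma\partial_th=e^{3h}$. Equivalently, $\dot Q/Q^2=(1+O(L^{-8}))\dot Q_0/Q_0^2$, where $Q_0$ belongs to $h_0$. Integrating from $t$ to $T$ gives
\begin{equation}\label{eq:liouville}
h=h_0-\tfrac23\log\bigl(x+(1-x)y(t)\bigr)+O(L^{-8}),\qquad
x=\frac{Q_0(T)}{Q(T)}\le1,\quad y=1-\frac{Q_0}{Q_0(T)}.
\end{equation}
Also, $h-h_0$ is nondecreasing up to an error $O(L^{-8})$ in $\|\cdot\|_*$.

Put $\tau_1=Q_0(T)e^{-3h_0(T)}$, $\tau'=x\tau_1$ and $H=h(T)$. By (S2), or trivially for the rest state,
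\[
\tau_1\asymp\frac\tau{1+D},\qquad y\asymp\min\Bigl(1,\frac{T-t}{\tau_1}\Bigr),\qquad e^{h_0-h_0(T)}\le C\Bigl(1+\frac{T-t}{\tau_1}\Bigr)^{-2/3}.
\]
Therefore, with $z=(T-t)/\tau'$, we have on $[t_1,T]$
\begin{equation}\label{eq:profile}
h\le H+C-\tfrac23\log(1+z),\qquad h\ge H-C\quad\text{if }z\le1 .
\end{equation}
Both integrals in \eqref{eq:range} are then comparable to $\tau'$, so \eqref{eq:range} holds.

Stop at the first step for which
\begin{equation}\label{eq:stop}
\tau'e^{2(H+R-L)}\ge e^{-\theta^7L}.
\end{equation}
For both kinds of starting state, $\tau_1e^{3h_0(T)/2}=e^{-2L+O(\theta^3L)}$. By \eqref{eq:liouville} at $t=T$, the left side of \eqref{eq:stop} is therefore $\exp(H/2-4L+O(\theta^3L))$. Each step raises $H$ by $\delta_*(1+o(1))$. The phase ends after at most $9L/\delta_*$ steps, with
\[
H=8L+O(\theta^3L),\qquad x\le e^{-L},\qquad \tau'e^{2(H+R-L)}\le2e^{-\theta^7L}.
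\]
From now on $H$ and $\tau'$ keep these values, and $h_1$ denotes the path just obtained. The defect bound gives $y=xz(1+O(\theta^9))$ for $z\le L$. Hence
\begin{equation}\label{eq:fine}
h_1=H-\tfrac23\log(1+z)+O(\theta^9)\qquad(0\le z\le L).
\end{equation}

\emph{Phase 2: lifting.} Take $\delta=e^{-\theta L}$. For $j=0,\dots,5$ set
\[
s_j=T-\tau'\bigl(1+(5-j)\theta^4\bigr),\qquad a_j=H-\tfrac23\log\bigl(2+(5-j)\theta^4\bigr).
\]
Then $a_{j+1}-a_j\ge\theta^4/4$. By \eqref{eq:profile} and \eqref{eq:fine}, $h_1\le a_j+C\theta^9$ on $[t_1,s_j]$ and $h_1\ge a_j-C\theta^9$ on $[s_j,T]$.

Let $B$ be the sum of the integral terms in \eqref{eq:step} over the steps made so far in this phase. For the next step use
\[
a=a_1,\qquad f=\mathbf 1_{[a_1,\,a_4+B(s_5)]}.
\]
Then $B$ is nondecreasing and $h=h_1+B+O(L^{-8})$. We claim that
\begin{equation}\label{eq:flat}
B(s_0)\le L^{-8},\qquad B(T)-B(s_5)\le L^{-8}.
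\end{equation}
As long as this holds, $h$ lies at least $\theta^4/5$ below the support of $f$ on $[t_1,s_0]$. It lies at least $\theta^4/5$ above that support on $[s_5,T]$. On both intervals the Gaussian tail gives $w(h)\le L^{-20}m_a(h)$. Summing over the steps proves \eqref{eq:flat}.

On $[s_2,s_3]$ the path lies at least $\theta^4/5$ inside the support of $f$, so $w(h)\ge1/2$ there. Since $\cI\asymp\tau'$, each step raises $B(s_5)$ by an amount between $c\theta^4\delta_*$ and $\delta_*$. Stop when $B(s_5)\ge R$.

\emph{Phase 3: turning.} Keep $\delta=e^{-\theta L}$ and $a=a_1$, and use
\[
f=-\mathbf 1_{[H+R/4,\,\infty)}.
\]
Let $-B'$ be the sum of the integral terms of this phase, and let $D'$ be the sum of the numbers $\delta_*\tau'/\cI$. Stop when $D'\ge R/2$. We have $0\le\dot B'\le D'/\tau'$, and $B'(s_0)\le L^{-8}$ as in Phase 2. On $[s_5,T]$, therefore,
\[
h\ge H+R-(1+5\theta^4)D'-1\ge H+R/3 .
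\]
Hence $\dot B'=(1-O(e^{-L}))D'/\tau'$ on $[s_5,T]$. Again $\cI\asymp\tau'$. Phases 2 and 3 each take fewer than $L^2/\delta_*$ steps.

\emph{Admissibility of every step.} In Phases 2 and 3, the left side of \eqref{eq:range} is at most $Ce^{2R}\tau'$, whereas $\sd=\theta^2L$. So \eqref{eq:range} holds. In all three phases, on $[t_1,T]$,
\[
h_0-1\le h\le H+R+C-\tfrac23\log(1+z).
\]
By the lower bound and (S3), $\tau e^{2\Lambda}\le C\kappa^2$. This is also clear for the rest state. By the upper bound and the stopping rule,
\[
\tau'e^{-2\Lambda}\le Ce^{-\theta^7L}(1+z)^{-4/3}.
\]
These estimates prove \eqref{eq:A2}. By (S1), $|\Lambda(0)|+\Var(0,t_1)\le2L$, while $\Var(t_1,T)\le9L$. With the defect bound, this proves \eqref{eq:A1}.

Condition (I) is preserved by Proposition~\ref{prop:step}. Consider (P). Its requirements on $[0,t_1]$ follow from (S1). The integral $\int_{t_1}^T(\dot h)_-$ is at most $2$ in Phases 1 and 2, and at most $R$ in Phase 3. On $[t_1,t_1+\tau/L]$ we have $y\ge1/2$, so $|h|\le3$ by \eqref{eq:liouville}; the later phases change $h$ there only by $O(L^{-8})$. By (S3), $\tau/L\ge e^{-2L-\sd}$. Finally,
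\[
e^{2L}J\ge ce^{2L}\tau_1e^{2D}\ge e^{\theta^3L/11}\quad\text{in Phase 1},\qquad
e^{2L}J\ge ce^{2L}\tau'e^{2H}\ge e^{3L}\quad\text{afterwards}.
\]
In both cases $e^{2L}J\ge\delta^{-8}$.

\emph{The new level.} Exchange the axes and put $t_0'=t_1$, $t_1'=s_5$ and $L'=h(s_5)-L$. Then $T-t_1'=\tau'$. Since $B'(s_5)\le5\theta^4D'+L^{-8}$,
\[
H+R-L-C\theta^7L\le L'\le H+R-L+1 .
\]
Thus $L'=7L+O(\theta^3L)$, and $e^{-C\theta^7L}\le\tau'e^{2L'}\le Ce^{-\theta^7L}$. This is (S3).

The new function $h$ is $h(s_5)-h$. Its positive variation on $[t_1,s_5]$ is at most $2+5\theta^4D'$. Also $2L\le2L'/5$. This proves (S1).

By \eqref{eq:liouville}, for $z\le1$ the variation of $h_1$ on $[T-z\tau',T]$ exceeds that of $h_0$ by at most
\[
\tfrac23\log\bigl(1+(1+C\theta^9)z\bigr)+CL^{-8}.
\]
Take $z=1$ and use \eqref{eq:flat} and the formula for $\dot B'$. This gives (S2) with $D'=R/2+O(\delta_*)$. Take $z=(L')^{-2}$ and use \eqref{eq:A2}. This shows that the defect increases by at most $C/L$.
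\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $L_0$ large and $T=e^{-7L_0/2}$. Starting from the rest state, apply Proposition~\ref{prop:reversal} repeatedly. The defects stay below $C\sum_nL_n^{-1}\le\theta^9/2$, so the iteration never stops. We obtain regular solutions $(u^n,F^n)$ on $[0,T]$, $n\ge1$, at levels $L_n\ge6^nL_0$. Their times $t_1^n$ increase to $T$ by (S3). In the original axes,
\begin{equation}\label{eq:peaks}
\Lambda^n(t_1^n)=(-1)^nL_n,\qquad |\Lambda^{n+1}-\Lambda^n|\le L_n^{-1}\quad\text{on }[0,t_1^n].
\end{equation}
We choose the balls in Proposition~\ref{prop:step} inside $\{|x|<\varepsilon\}$ and shrinking to the origin.

Put $s=2/p_0$, write $\B^\sigma$ for $\B^\sigma_{p_0,1}$, and fix $t<T$. The stretches of all solutions in the construction are uniformly bounded on $[0,t]$. Summing \eqref{eq:cost} over the steps gives, once $t_1^n\ge t$,
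\begin{equation}\label{eq:cauchy}
\|F^{n+1}-F^n\|_{C([0,t];\B^s)}+\|u^{n+1}-u^n\|_{L^1(0,t;\B^{s+1})}\le C_tL_n^2e^{-\theta^4L_n/2}.
\end{equation}
The algebra property of $\B^s$ and interpolation give
\[
\|u\otimes u'\|_{\B^s}\le C\bigl(\|u\|_{\B^{s-1}}\|u'\|_{\B^{s+1}}+\|u\|_{\B^{s+1}}\|u'\|_{\B^{s-1}}\bigr).
\]
Use this in Duhamel's formula, recalling that $u^n(0)=0$. Gronwall's lemma shows first that $u^n$ is bounded in $C([0,t];\B^{s-1})$, and then that it is Cauchy there. The limit $(u,F)$ solves \eqref{eq:system} in the class \eqref{eq:class} on every $[0,t]$ with $t<T$. By Besov embedding the same is true for all $p\in[p_0,\infty)$. It is the unique such solution by \cite{Guo}.

The first reversal uses steps of type (I), so $\|F^1(0)-I\|_{L^\infty}\le e^{-L_0}$. At $t=0$, estimate \eqref{eq:cauchy} holds for all $n\ge1$ with an absolute constant. Hence $\|F^n(0)-I\|_{L^\infty}\le\varepsilon$ for all $n$, if $L_0$ is large. The associated maps $Z^n\in\mathcal D$ converge in $C^1$ to an area-preserving map $Z$. It is a diffeomorphism because $\nabla Z$ is uniformly close to $I$. Outside any neighbourhood of the origin the sequence $F^n(0)$ is eventually constant, so $Z$ is smooth there. The constraints pass to the limit, since the bracket of two divergence-free columns is the divergence of a quadratic expression.

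By \eqref{eq:peaks}, the limiting stretch satisfies $|\Lambda(t_1^n)-(-1)^nL_n|\le1$. Thus $F(t,0)$ is unbounded as $t\uparrow T$. Since $\B^{2/p}_{p,1}\subset C_b$, the lifespan is exactly $T$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:smooth} and~\ref{cor:oldroyd}]
The solutions $(u^n,F^n)$ prove the first corollary. For the second, take $\sigma=FF^\top$.
\end{proof}

\section{Limitations and open directions}

Theorem~\ref{thm:main} does not settle global regularity for smooth data, or for data in $H^2$. A reversal at level $L$ uses exponentially many scales, and Proposition~\ref{prop:insert} does not quantify their separation. We therefore obtain no H\"older modulus for $F_0$ at the origin.

The exponent $p_0$ is large and has not been optimized. A cell contains many oscillations, and its critical norm is small only when the integrability exponent is high. The case of small $p$ is not decided here.

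We have treated only the plane, where the Navier--Stokes part of the system is globally regular, so the singularity is due to elasticity. An extension to $\R^d$ would require cells localized in the remaining directions.

\appendix
\section{Insertion of a cell}\label{sec:app}

We prove Proposition~\ref{prop:insert}. Constants here may depend on the given solution and cell. If $w(0)=0$, Morrey's inequality gives $|w(x)|\le C|x|^{1/4}\|\nabla w\|_{H^1}$. Hence
\begin{equation}\label{eq:morrey}
\|w\cdot\nabla M\|_{H^3}\le C\|\nabla w\|_{H^3}\|M\|_{\X^4}.
\end{equation}

\subsection{Compactly supported approximation}
Write $v=\nabla^\perp\Psi$, with $\Psi$ odd in each variable. On a centred annulus, $\Psi$ is orthogonal to all affine functions. Poincar\'e's inequality therefore bounds $\Psi$ and $\nabla\Psi$ there by $\nabla^2\Psi$, with scale-invariant constants. Cutting off $\Psi$ at a large radius and approximating in time, we find symmetric divergence-free fields $\tilde v\in C_c^\infty((0,T)\times\R^2)$ with $\nabla\tilde v\to\nabla v$ in $L^2_T\X^6$.

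Let $\tilde G=\bF+\tilde M$ solve the transport equation in \eqref{eq:model}, with velocity $\tilde v$ and with $\tilde G(t_0)=G(t_0)$. Then $\tilde M$ is compactly supported, and $\tilde G(0)=(\nabla\tilde Z)^{-1}\bF(0)$ for some $\tilde Z\in\mathcal D$. Linear transport estimates bound $\tilde M$ uniformly in $L^\infty_T\X^4$. With \eqref{eq:morrey}, they also give $\tilde G-G\to0$ in $L^\infty_TH^3$. Consequently
\[
-\Delta\tilde v+\nabla\tilde q=\diver(\tilde G\tilde G^\top+\tilde R),\qquad \|\tilde R\|_{L^2_TH^3}\to0 .
\]

\subsection{Restoring inertia}
Fix one such approximation. Take $u^+(0)=0$ and
\[
F^+(0,x)=(\nabla\tilde Z)^{-1}(x/\ell)\,F\bigl(0,\ell\tilde Z(x/\ell)\bigr).
\]
The inverse of this matrix is the gradient of a composition of two elements of $\mathcal D$. The assertions about the datum hold for small $\ell$.

Put $u_\ell(t,x)=\ell^{-1}u(t,\ell x)$ and $F_\ell(t,x)=F(t,\ell x)$. The functions $\nabla u_\ell$, $F_\ell$ and $\ell^{-1}\nabla F_\ell$ are bounded in every $W^{k,\infty}$. Moreover $u_\ell\to Ax$ and $F_\ell\to\bF$ in $C^k_{\mathrm{loc}}$, uniformly in time. Write the new local solution as
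\[
\ell^{-1}u^+(t,\ell x)=u_\ell+\tilde v+w,\qquad F^+(t,\ell x)=F_\ell+\tilde M+M .
\]
Set $u_1=u_\ell+\tilde v$, $F_1=F_\ell+\tilde M$ and $D_t=\partial_t+(u_1+w)\cdot\nabla$. Then
\begin{align*}
\ell^2(D_tw+w\cdot\nabla u_1)-\Delta w+\nabla q&=\diver\bigl(MF_1^\top+F_1M^\top+MM^\top-\tilde R+r_1\bigr)+\ell^2r_2,\\
D_tM+w\cdot\nabla F_1&=\nabla(u_1+w)M+(\nabla w)F_1+r_3 .
\end{align*}
The remainders are supported in a fixed compact set. As $\ell\to0$, the terms $r_1$, $r_3$ and $M(0)$ tend to zero in $H^3$, and $r_2$ stays bounded in $H^3$, uniformly in time. Also $w(0)=0$.

Let $\mathcal E=\ell^2\|w\|_{H^3}^2+\|M\|_{H^3}^2$. We have $\|w\cdot\nabla F_\ell\|_{H^3}\le C\ell\|w\|_{H^3}$. The term $w\cdot\nabla\tilde M$ is controlled by \eqref{eq:morrey}, because $w$ is symmetric. The usual product and commutator estimates then give, while $\mathcal E\le1$,
\[
\dot{\mathcal E}+\|\nabla w\|_{H^3}^2\le C\bigl(1+\|\nabla\tilde v\|_{H^5}\bigr)\mathcal E+C\|\tilde R\|_{H^3}^2+o(1)\qquad(\ell\to0).
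\]
Here $C$ is independent of $\ell$ and of the approximation. By Gronwall's lemma,
\[
\limsup_{\ell\to0}\Bigl(\sup_t\mathcal E+\int\|\nabla w\|_{H^3}^2\,dt\Bigr)\le C\|\tilde R\|_{L^2_TH^3}^2 .
\]
Choose first the approximation and then $\ell$. The bound $\mathcal E\le1$ is improved, and the $H^3$ bound continues the solution to $[0,T]$ in every $H^k$. Uniqueness preserves the symmetry. The stated estimate follows. \qed

\end{document}
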